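\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\hcal}{\mathcal{H}}
\newcommand{\fcal}{\mathcal{F}}
\newcommand{\dcal}{\mathcal{D}}
\newcommand{\ecal}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{maintheo}{{\sc Theorem}}
\newtheorem{cor}[maintheo]{{\sc Corollary}}
\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title[Multiplicities in large rank]{Hive combinatorics and asymptotics of tensor product multiplicities in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential order of the multiplicities of irreducibles in tensor products and tensor powers of representations of $U(n)$, when the rank $n$ tends to infinity and the highest weights have entries of order $n$. The exponent is $n^2$ times the value of a variational problem with a universal surface tension. We obtain the full large deviation principle for the decomposition, for arbitrary limit shapes of the factors, and pointwise asymptotics for weights in the open Weyl chamber and in the interior of the Horn cone. For Littlewood--Richardson coefficients, only an upper bound and a lower bound at special shapes were known. The proof rests on a method for gluing integral hives.
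\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $V_\lambda$ be the irreducible representation of $U(n)$ with highest weight $\lambda$, and let $a(\lambda^1,\dots,\lambda^N;\nu)$ be the multiplicity of $V_\nu$ in $V_{\lambda^1}\otimes\cdots\otimes V_{\lambda^N}$. For $N=2$ this is a Littlewood--Richardson coefficient. We fix $N\ge2$, let the rank $n$ grow, and find the exponential order of
\begin{itemize}
\item the total multiplicity of the $V_\nu$ whose highest weight is near a given shape;
\item the individual multiplicities $a(\lambda^1,\dots,\lambda^N;\nu)$;
\item the number of integral hives near a given continuum hive.
\end{itemize}

For a fixed group and $N\to\infty$, the asymptotics of multiplicities in $V_\lambda^{\otimes N}$ were found by Biane \cite{B1} in the central limit region and by Tate and Zelditch \cite{TZ} in the large deviations region; see also \cite{PR}. The exponent in \cite{TZ} is a Legendre transform of the logarithm of the character. Equivalently, the elementary inequality
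\begin{equation}\label{char}
a(\lambda^1,\dots,\lambda^N;\nu)\le\inf_{\tau\in\R^n}\frac{\chi_{\lambda^1}(e^\tau)\cdots\chi_{\lambda^N}(e^\tau)}{\chi_\nu(e^\tau)}
\end{equation}
is sharp there on the exponential scale.

In large rank the typical summand is known from the laws of large numbers of Biane \cite{B2} and Bufetov--Gorin \cite{BG}. The large deviations have been harder to obtain. Belinschi, Guionnet and Huang \cite{BGH} tilted by characters, as in \eqref{char}. For weight multiplicities this gave them a full large deviation principle; see also \cite{HM}. For Littlewood--Richardson coefficients it gave an upper bound, with a matching lower bound only at special shapes. The character bound itself cannot be sharp in general. For instance, the trivial representation occurs once in $V_\lambda\otimes V_\lambda^*$, while the right side of \eqref{char} is $(\dim V_\lambda)^2$, which grows like $e^{cn^2}$.

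The other close predecessor of this article is the work of Narayanan and Sheffield \cite{NS} on the semiclassical analogue, the spectrum of a sum of two random Hermitian matrices. They proved a large deviation principle by estimating volumes of polytopes of real hives. Multiplicities count the lattice points of these polytopes. At our scale the second differences of a hive are of order one, so lattice points cannot be replaced by volume. Integral hives cannot be averaged or rounded entry by entry, and their surface tension turns out not to be concave.

To state the results we introduce hives. Let $E=\{x\in\R^3:x_1+x_2+x_3=0\}$ and $\Lambda=E\cap\Z^3$. The lines $x_k\in\Z$ cut $E$ into \emph{little triangles}, with edge vectors
\[
e_1=(0,1,-1),\qquad e_2=(-1,0,1),\qquad e_3=(1,-1,0).
\]
For $\{i,j,k\}=\{1,2,3\}$ put
\[
R_kh(x)=h(x)+h(x+e_i+e_j)-h(x+e_i)-h(x+e_j).
\]
The four points involved form a \emph{rhombus of type $k$}, and we write $Rh$ when the type does not matter. A \emph{hive} on a convex union of little triangles is a real function on its lattice points with $Rh\ge0$ on every rhombus. Equivalently, its extension that is affine on each little triangle is concave. We always use this extension. Differences of $h$ along edges are called \emph{increments}, and a hive is \emph{integral} if its values are integers.

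For $s\in[0,\infty)^3$, the quadratic form
\[
Q_s(x)=-\tfrac12(s_1x_1^2+s_2x_2^2+s_3x_3^2)
\]
is a hive with $R_kQ_s=s_k$. We write $\one=(1,1,1)$ and $Q=Q_\one$. The hive $Q$ is integral. Let $P=[0,1]e_1+[0,1]e_2$, and normalize area so that $P$ has area one. Let $Z_L(s,\delta)$ be the number of integral hives $h$ on $LP$ with $|h-Q_s|\le\delta L^2$. The \emph{surface tension} is
\begin{equation}\label{sigma}
\sigma(s)=\inf_{\delta>0}\ \limsup_{L\to\infty}\ L^{-2}\log Z_L(s,\delta).
\end{equation}

A \emph{continuum hive} on a little triangle is a Lipschitz function $H$ such that
\[
H(x)+H(x+te_i+ue_j)\ge H(x+te_i)+H(x+ue_j)\qquad(i\ne j,\ t,u>0)
\]
whenever the four points lie in the triangle. Then $n^2H(x/n)$ is a hive for every $n$, so $H$ is concave. By Alexandrov's theorem \cite{EG}, $H$ has a second order Taylor expansion at almost every point $x$. Its quadratic term is $Q_{s_H(x)}$ for a unique $s_H(x)\in[0,\infty)^3$, and $s_H$ is integrable.

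\subsection{Statement of results on multiplicities}

A \emph{profile} is a bounded nonincreasing function on $(0,1)$. The profile of a dominant weight $\lambda$ of $U(n)$ is $\bar\lambda(t)=\lambda_{\lceil nt\rceil}/n$. A sequence of dominant weights $\lambda_n$ \emph{has profile} $\lambda$ if the $\bar\lambda_n$ are uniformly bounded and tend to $\lambda$ in $L^1$. The half sums $\rho_n$ of the positive roots have profile $\rho(t)=\frac12-t$. Duals are given by $\nu^*_i=-\nu_{n+1-i}$ and $\nu^*(t)=-\nu(1-t)$.

Let $\Pi=T_1\cup\dots\cup T_{N-1}$ be a row of consecutive little triangles between two adjacent parallel lattice lines. It is a convex polygon with $N+1$ boundary edges. A continuum hive on $\Pi$ is a continuous function that is a continuum hive on each $T_j$. Its counterclockwise derivative along a boundary edge is a profile. Given profiles $\bl=(\lambda^1,\dots,\lambda^N)$ and $\nu$, assign $\lambda^1$ to a boundary edge of $T_1$, assign $\lambda^{j+1}$ to a further boundary edge of $T_j$ for each $j$, and assign $\nu^*$ to the remaining edge. Let $\hcal(\bl;\nu)$ be the set of continuum hives on $\Pi$ with these boundary profiles, normalized to vanish at a fixed vertex. Put
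\begin{equation}\label{Phi}
\Phi(\bl;\nu)=\sup_{H\in\hcal(\bl;\nu)}\int_\Pi\sigma(s_H(x))\,dx,
\end{equation}
with $\Phi=-\infty$ if there is no such hive.

\subsubsection{Large deviations}

The first result has no regularity hypothesis. The weights may lie on walls of the Weyl chamber, and the profiles may lie on the boundary of the Horn cone.

\begin{maintheo}\label{LD}
Let $\bl_n=(\lambda^1_n,\dots,\lambda^N_n)$ be dominant weights of $U(n)$ with profiles $\bl$. For every profile $\nu$,
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \frac1{n^2}\log\sum_{\|\bar\kappa-\nu\|_{L^1}<\delta}a(\bl_n;\kappa)=\Phi(\bl;\nu),
\]
and the same holds with $\liminf$ in place of $\limsup$. The supremum in \eqref{Phi} is attained whenever $\hcal(\bl;\nu)$ is nonempty.
\end{maintheo}

Two probability measures on profiles are attached to a tensor product:
\[
M_n=\frac{\sum_\kappa a(\bl_n;\kappa)\,\delta_{\bar\kappa}}{\sum_\kappa a(\bl_n;\kappa)},\qquad
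M_n'=\frac{\sum_\kappa a(\bl_n;\kappa)\dim V_\kappa\ \delta_{\bar\kappa}}{\prod_j\dim V_{\lambda^j_n}}.
\]
The first counts summands, as in \cite{TZ}. The second weights them by dimension, as in \cite{BG}. Put
\[
\dcal(\lambda)=\iint_{0<t<u<1}\log\Big(1+\frac{\lambda(t)-\lambda(u)}{u-t}\Big)\,dt\,du.
\]

\begin{cor}\label{LDP}
Under the hypothesis of Theorem \ref{LD}, $M_n$ and $M_n'$ satisfy large deviation principles in $L^1(0,1)$ with speed $n^2$. Their rate functions are, respectively,
\[
\max_\kappa\Phi(\bl;\kappa)-\Phi(\bl;\nu)\qquad\text{and}\qquad\sum_j\dcal(\lambda^j)-\dcal(\nu)-\Phi(\bl;\nu).
\]
\end{cor}

\subsubsection{Pointwise asymptotics}

For individual multiplicities we use hypotheses of the same kind as in \cite{TZ}: the weights lie in the open Weyl chamber, and their limit is an interior point. Call $(\bl;\nu)$ \emph{interior} if
\[
\hcal(\lambda^1-\theta\rho,\dots,\lambda^N-\theta\rho;\ \nu-\theta\rho)\ne\emptyset\quad\text{for some }\theta>0.
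\]
Say that $\lambda_n$ has profile $\lambda$ \emph{uniformly} if
\[
\max_i\Big|\lambda_{n,i}-n^2\int_{(i-1)/n}^{i/n}\lambda(t)\,dt\Big|=o(n).
\]
When $\lambda$ is continuous, this means that $\bar\lambda_n\to\lambda$ uniformly.

\begin{maintheo}\label{PW}
Let $\lambda^1_n,\dots,\lambda^N_n,\nu_n$ be weights of $U(n)$ in the open Weyl chamber, with $\sum_{i,j}\lambda^j_{n,i}=\sum_i\nu_{n,i}$. Suppose that they have profiles $\bl,\nu$ uniformly and that $(\bl;\nu)$ is interior. Then
\[
a(\bl_n;\nu_n)=\exp\big(n^2\,\Phi(\bl;\nu)+o(n^2)\big).
\]
\end{maintheo}

In all of these statements $n$ may be restricted to a subsequence.

\subsection{Statement of results on hives}

The results above come from a variational principle for integral hives. Let $H$ be a continuum hive on a little triangle $T$, and let $K$ be strictly larger than the Lipschitz constants of $H$ in the directions $e_1,e_2,e_3$. Let $W_n(H,\delta)$ be the number of integral hives $h$ on $nT$ with increments bounded by $Kn$ and with $|h(x)-n^2H(x/n)|\le\delta n^2$ everywhere.

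\begin{maintheo}\label{HIVE}
We have
\[
\lim_{\delta\to0}\ \limsup_{n\to\infty}\ \frac1{n^2}\log W_n(H,\delta)=\int_T\sigma(s_H(x))\,dx,
\]
and the same holds with $\liminf$ in place of $\limsup$.
\end{maintheo}

\begin{maintheo}\label{SIG}
The function $\sigma$ is finite, continuous and symmetric on $[0,\infty)^3$. It is nondecreasing and concave in each variable separately. It vanishes when $s_1s_2s_3=0$ and is positive otherwise. It is not concave.
\end{maintheo}

The plan of cutting the domain into cells on which the limit is nearly homogeneous goes back to Cohn, Kenyon and Propp \cite{CKP}, and was applied to real hives in \cite{NS}. The main difficulty here is to reassemble integral pieces. We perturb each piece to a real hive that is strictly concave on a thin frame and still integral inside the frame. Such pieces can be joined by cutoff functions. We then restore integrality without disturbing the insides, using Karzanov's strengthening \cite{K} of the Knutson--Tao saturation theorem. For Theorem \ref{PW} the boundary values must also be matched exactly, and we do this by interpolating between three hives produced by jeu de taquin.

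\subsection{Organization}
Theorems \ref{HIVE} and \ref{SIG} are proved in Section \ref{S1}, except for the failure of concavity. Theorem \ref{LD}, Corollary \ref{LDP} and Theorem \ref{PW} are deduced in Section \ref{S2}. Section \ref{S3} treats multiples of $\rho$ and completes the proof of Theorem \ref{SIG}. Section \ref{S4} records what remains open.

\section{Asymptotics of the number of hives}\label{S1}

A hive on $n\Pi$ will mean a function on its lattice points that is a hive on each $nT_j$. No condition is imposed on rhombi that straddle two triangles. We begin with four elementary facts.

\smallskip
(a) The rhombus inequalities say that the increments along adjacent parallel rows interlace. Hence, on a triangle, every increment parallel to a side lies between the extreme increments on that side. The increments around a little triangle sum to zero. So if the boundary increments of a hive on $n\Pi$ are $O(n)$, then all its increments are $O(n)$.

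\smallskip
(b) A hive on $LP$ or $nT$ is determined by its boundary values and the numbers $R_3h$, because $R_3h(x)$ determines $h(x+e_1+e_2)$ from three of its neighbors. The sum of these numbers telescopes. It is at most $(s_3+4\delta)L^2$ for a hive counted by $Z_L(s,\delta)$, and at most $2Kn^2$ for a hive counted by $W_n(H,\delta)$.

\smallskip
(c) On a given set of at most $aL^2$ sites, the number of arrays of nonnegative integers with sum at most $bL^2$ is at most $\exp(L^2\gamma(a,b))$, where
\[
\gamma(a,b)=(a+b)\log(a+b)-a\log a-b\log b .
\]
For fixed $b$, this tends to zero with $a$.

\smallskip
(d) Write $w_{00},w_{10},w_{01},w_{11}$ for the values of a function $w$ at $x$, $x+e_i$, $x+e_j$, $x+e_i+e_j$. Then
\begin{multline}\label{prod}
R(\chi w)=\chi_{00}\,Rw+(\chi_{10}-\chi_{00})(w_{11}-w_{10})\\
+(\chi_{01}-\chi_{00})(w_{11}-w_{01})+(R\chi)\,w_{11}.
\end{multline}

From (b) and (c) we get the upper bounds in
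\begin{equation}\label{crude}
0\le\sigma(s)\le\gamma(1,s_3)\le1+s_3 .
\end{equation}
For the lower bound, take $\sum_k\varphi_k(x_k)$ with $\varphi_k(0)=0$ and $\varphi_k(t+1)-\varphi_k(t)=\lfloor-s_kt\rfloor$. This is an integral hive within $O(L)$ of $Q_s$ on $LP$. Since $Z_L(s',\delta)\le Z_L(s,2\delta)$ for $s'$ near $s$, the function $\sigma$ is upper semicontinuous. In particular $\sigma(s_H)$ is integrable.

We use the following theorem.

\begin{theo}[Karzanov \cite{K}]\label{KAR}
Let $u$ be a real hive on a convex union of little triangles. There is an integral hive that has the same increments as $u$
\begin{itemize}
\item on every boundary edge on which the increment of $u$ is an integer, and
\item on every little triangle on which all three increments of $u$ are integers.
\end{itemize}
\end{theo}

In \cite{K} the array of increments is called a concave cocirculation. The theorem also holds for hives on $n\Pi$. Indeed, for each line $x_k=b$ separating two of the triangles, add $-B|x_k-b|$ with $B$ a large integer. This makes $u$ concave on the convex polygon $n\Pi$. Apply the theorem and subtract the added functions, which are integral and affine on each $nT_j$.

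\subsection{The upper bound in Theorem \ref{HIVE}}

Fix $m$, and consider the cells $C=(z+P)/m$, $z\in\Lambda$, that lie in the interior of $T$. Put $L=\lfloor n/m\rfloor$. Let $W_n(C,\delta)$ be the number of integral hives on $L(z+P)$ within $\delta n^2$ of $n^2H(x/n)$, and put
\[
e(C)=\lim_{\delta\to0}\ \limsup_{n\to\infty}\ L^{-2}\log\max(1,W_n(C,\delta)).
\]

Let $x$ be an interior point at which $H$ has a Taylor expansion, and let $C_m(x)$ be a cell containing $x$. Given $\eta>0$, for large $m$ the function $H$ is within $\eta m^{-2}$ of its Taylor polynomial on a neighborhood of $C_m(x)$. A real affine function can be approximated within $O(L)$ on $LP$ by an integral one. Hence $W_n(C_m(x),\delta)\le Z_L(s_H(x),2\eta)$ for small $\delta$ and large $n$. Therefore
\begin{equation}\label{cell}
\limsup_{m\to\infty}e(C_m(x))\le\sigma(s_H(x))\quad\text{for almost every }x.
\end{equation}

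Fix $A>0$. Call a cell good if $e(C)\le A$, and let $\beta$ be the area of the part of $T$ outside the good cells. By (b), a hive counted by $W_n(H,\delta)$ is determined by its boundary values, its restrictions to the good cells, and $\beta n^2+O(n)$ further values of $R_3h$. There are $e^{O(n\log n)}$ choices of boundary values. So by (c),
\[
\lim_{\delta\to0}\limsup_{n\to\infty}\frac1{n^2}\log W_n(H,\delta)\le\sum_{C\text{ good}}m^{-2}e(C)+\gamma(\beta,2K).
\]
Let $m\to\infty$. By \eqref{cell} and Fatou's lemma for functions bounded by $A$, the upper limit of the sum is at most $\int_T\sigma(s_H)$. The upper limit of $\beta$ is at most the area of $\{\sigma(s_H)\ge A\}$, which tends to zero as $A\to\infty$. This proves the upper bound.

\subsection{Two constructions with real hives}

An integral hive of small average curvature has $Rh=0$ on most rhombi. The first lemma provides one that can be made strictly concave on any prescribed set, by a perturbation supported near that set.

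\begin{lem}\label{open}
Let $\theta=1/M$, where $M$ is a positive integer. There are an integral hive $G$ on $\Lambda$ and constants $c_M,C_M>0$ with the following property. For every set $\fcal$ of rhombi there is a real hive $G_\fcal$ on $\Lambda$ such that
\begin{itemize}
\item $|G_\fcal-\theta Q|\le C_M$ everywhere;
\item $RG_\fcal\ge c_M$ on $\fcal$;
\item $G_\fcal=G$ at all points at distance more than $C_M$ from $\fcal$.
\end{itemize}
\end{lem}

\begin{proof}
Let $\varphi$ be the piecewise linear interpolation of $-t(t-M)/(2M)$ at the points of $M\Z$. It is integral on $\Z$, and its slope drops by one at each multiple of $M$. Put $G(x)=\sum_k\varphi(x_k)$. Since $\sum_k x_k=0$, the difference $G-\theta Q$ is bounded.

For $a\in M\Lambda$ put
\[
p_a(x)=\sum_k\min(0,x_k-a_k)=-\max_k|x_k-a_k| .
\]
Then $G-p_a$ is a hive, obtained from $G$ by removing the three creases through $a$. For an integer $r\ge1$, the function $\min(p_a,-r)$ is concave and is affine on each little triangle, so it is also a hive. It differs from $p_a$ only inside the hexagon $\max_k|x_k-a_k|<r$.

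Let $\varrho$ be the rhombus of type $3$ at $x$; the other types are symmetric. Let $a_1,a_2$ be the least multiples of $M$ greater than $x_1,x_2$. Put $a_3=-a_1-a_2$ and $r=x_3-a_3\in[2,2M]$. The function $\min(p_a,-r)$ equals $-r-1$ at $x+e_2$ and equals $-r$ at the other three vertices of $\varrho$. Thus
\[
B_\varrho=\min(p_a,-r)-p_a
\]
is a nonzero integral function, bounded by $2M$ and supported within distance $O(M)$ of $\varrho$. Moreover $G+B_\varrho=(G-p_a)+\min(p_a,-r)$ is a hive with $R(G+B_\varrho)\ge1$ on $\varrho$.

Choose $J=J(M)$ so that each rhombus meets the support of fewer than $J$ of the functions $B_\varrho$. Put
\[
G_\fcal=G+J^{-1}\sum_{\varrho\in\fcal}B_\varrho .
\]
On any given rhombus, $G_\fcal$ is a convex combination of $G$ and some of the hives $G+B_\varrho$. On a rhombus $\varrho\in\fcal$, we may include $G+B_\varrho$ with coefficient $1/J$. The lemma follows with $c_M=1/J$.
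\end{proof}

For $0<\eta<1/10$, put $P_\eta=[\eta,1-\eta]e_1+[\eta,1-\eta]e_2$. The \emph{frame} of $LP$ is the set of rhombi that meet the closure of $LP_\eta\setminus LP_{2\eta}$.

\begin{lem}\label{patch}
Let $A,c>0$ and $0<\eta<1/10$. For every sufficiently small $\delta_0>0$ there is $L_0$ such that the following holds for $L\ge L_0$. Let $s\in[0,A]^3$ and let $\ell$ be affine. Let $f,g$ be real hives on $LP$ within $\delta_0L^2$ of $Q_s+\ell$, with $Rf,Rg\ge c$ on the frame. Then there is a hive that lies between $f$ and $g$, equals $f$ on $LP_{2\eta}$, and equals $g$ outside $LP_\eta$.
\end{lem}

\begin{proof}
By concavity, an increment of $f$ in $LP_{\eta/2}$ lies between the difference quotients of $f$ over $\lceil\sqrt{\delta_0}L\rceil$ steps on either side of it. It therefore differs from the corresponding increment of $Q_s+\ell$ by $O_A(\sqrt{\delta_0}L)$. The same holds for $g$. So $w=f-g$ has size at most $2\delta_0L^2$, and has increments $O_A(\sqrt{\delta_0}L)$ on the frame.

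Choose a smooth $\chi_0:P\to[0,1]$ equal to $1$ on $P_{2\eta}$ and to $0$ outside $P_\eta$. Put $\chi(x)=\chi_0(x/L)$ and $u=g+\chi w$. On a rhombus outside the frame, $u$ equals $f$ or $g$. On the frame, \eqref{prod} gives
\[
Ru=\chi_{00}Rf+(1-\chi_{00})Rg+O_{A,\eta}(\sqrt{\delta_0})\ge c-O_{A,\eta}(\sqrt{\delta_0}),
\]
which is positive when $\delta_0$ is small.
\end{proof}

If $g$ is the restriction of a hive on a larger region, the modified function is again a hive on that region, since nothing changes near the boundary of $LP$.

\subsection{Gluing integral hives}

The next proposition gives the lower bounds in both Theorem \ref{HIVE} and Theorem \ref{PW}.

\begin{prop}\label{glue}
Let $g_n$ be real hives on $n\Pi$, with integer boundary values and increments $O(n)$, such that $n^{-2}g_n(nx)$ converges uniformly to a continuum hive $H$. Suppose that there are $c,C>0$ such that, for large $n$, we have $Rg_n\ge c$ on all rhombi at distance more than $C$ from the sides of the triangles $nT_j$. Let $\theta=1/M$ satisfy $s_H\ge\theta\one$ almost everywhere.

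Then for every $\delta>0$, the number of integral hives $h$ on $n\Pi$ that agree with $g_n$ on the boundary and satisfy $|h-g_n|\le\delta n^2$ is at least
\[
\exp\Big(n^2\int_\Pi\sigma(s_H-\theta\one)-o(n^2)\Big).
\]
\end{prop}

\begin{proof}
Write $F=\sigma(s_H-\theta\one)$ and fix a small $\eps>0$. Choose $A$ so that the set where $s_H\notin[0,A]^3$ has area less than $\eps$, and so that the integral of $F$ over this set is less than $\eps$. Choose $\eta<\min(\eps,1/10)$ with $\gamma(13\eta,A+2)<\eps$. Take $\delta_0<\eps$ and $L_0$ from Lemma \ref{patch}, for the constants $A$, $\min(c,c_M,\theta)$ and $\eta$.

\smallskip
\emph{Step 1: making the background quadratic.} Consider a point $x$ in the interior of some $T_j$ that is a Lebesgue point of $F$, at which $H$ has a Taylor expansion, and where $s=s_H(x)$ lies in $[\theta,A]^3$. For all small $r$, the cell $x+rP$ has three properties: it lies in the interior of $T_j$; on it, $H$ is within $\delta_0r^2/3$ of $Q_s$ plus an affine function; and the mean of $F$ over it is at most $F(x)+\eps$. By Vitali's covering theorem, there is a finite disjoint family of such cells that covers all but $2\eps$ of the area of $\Pi$ and satisfies
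\begin{equation}\label{vitali}
\sum_{\text{cells}}r^2\,\sigma(s-\theta\one)\ge\int_\Pi F-O(\eps).
\end{equation}

For large $n$, each dilated cell contains a lattice translate of $L'P$, where $L'=\lfloor nr\rfloor-1$. On this translate, $g_n$ is within $\delta_0L'^2$ of a polynomial $f=Q_s+\ell$. Apply Lemma \ref{patch} to $f$ and $g_n$ in each cell. We obtain a hive $g_n'$ with the boundary values of $g_n$ and with $|g'_n-g_n|=O(\eps)n^2$. In each cell, $g_n'$ equals $Q_s+\ell$ on a parallelogram of area $(1-4\eta)^2r^2n^2-O(n)$.

\smallskip
\emph{Step 2: inserting integral pieces.} Fix a cell. By \eqref{sigma}, there are arbitrarily large $L$ such that
\[
Z_L(s-\theta\one,\delta_0/2)\ge\exp\big(L^2(\sigma(s-\theta\one)-\eps)\big).
\]
Fix such an $L\ge L_0$, large in terms of all the preceding constants but independent of $n$. At most $13\eta L^2$ rhombi of type $3$ in $LP$ are not contained in the \emph{core} $LP_{3\eta}$. By (b), (c) and the choice of $\eta$, the hives just counted contain a family $\ecal$ with
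\begin{equation}\label{family}
|\ecal|\ge\exp\big(L^2(\sigma(s-\theta\one)-3\eps)\big),
\end{equation}
no two members of which have the same values of $R_3$ on the core.

Pack the parallelogram of Step 1 with lattice translates $z+LP$, leaving area $O(n)$ uncovered. Let $\fcal$ be the frame of $LP$. For each translate, choose any $h\in\ecal$, and put
\[
f(z+y)=h(y)+G_\fcal(y)+\ell_z(y),\qquad y\in LP.
\]
Here $\ell_z$ is an integral affine function within $O(L)$ of the affine function $g_n'(z+y)-Q_s(y)$. Then $f$ is a hive, $Rf\ge c_M$ on the frame, and
\[
|f-g_n'|\le\tfrac12\delta_0L^2+C_M+O(L)\le\delta_0L^2 .
\]
Since $\eta L$ is large compared with $C_M$, we have $G_\fcal=G$ on the core. So $f$ is integral there.

Apply Lemma \ref{patch} to $f$ and $g_n'$ in every translate of every cell. The result is a real hive $u$ on $n\Pi$ with the boundary values of $g_n$. It is integral on all the cores, and $|u-g_n|=O(\eps)n^2$ for large $n$.

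\smallskip
\emph{Step 3: restoring integrality.} By Theorem \ref{KAR}, there is an integral hive $\hat u$ with the same boundary values as $u$ and the same increments on every core. On a core, $R_3\hat u=R_3h+R_3G$. Thus $\hat u$ determines all the choices made in Step 2. By \eqref{vitali} and \eqref{family}, the number of distinct hives $\hat u$ is at least
\[
\exp\Big(n^2\int_\Pi F-O(\eps)n^2\Big)
\]
for large $n$.

It remains to locate $\hat u$. The function $w(x)=n^{-2}(\hat u-u)(nx)$ vanishes on $\partial\Pi$. By (a), its Lipschitz constant is bounded independently of $\eps$ and $n$. Its gradient vanishes on the rescaled cores, which cover all but $O(\eps)$ of the area. Hence $\|w\|_{L^1}=O(\eps)$, and the Lipschitz bound gives $\|w\|_{L^\infty}=O(\eps^{1/3})$. So $|\hat u-g_n|\le\delta n^2$ when $\eps$ is small. Letting $\eps\to0$ completes the proof.
\end{proof}

\noindent\emph{Completion of the proof of Theorem \ref{HIVE}.}
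We may assume that $T$ has a vertex at the origin. We first construct a single integral hive near $H$. Put $l=\lceil\sqrt n\rceil$ and $m=\lceil n/l\rceil$, and define
\[
k(z)=\lfloor lm^2H(z/m)\rfloor+2Q(z),\qquad z\in mT\cap\Lambda .
\]
Rounding down changes each $R$ by less than $2$, so $k$ is an integral hive. Put $h_n(x)=l\,k(x/l)$ on $nT$, using the piecewise affine extension of $k$. This is an integral hive whose increments are increments of $k$. Moreover $n^{-2}h_n(nx)\to H(x)$ uniformly, and the increments are bounded by $K_0n+o(n)$, where $K_0<K$ bounds the three Lipschitz constants of $H$.

Let $\fcal$ be the set of rhombi in $nT$ at distance more than $C_M$ from the boundary, and put $g_n=h_n+G_\fcal$. These hives satisfy the hypotheses of Proposition \ref{glue}, with $\Pi=T$ and with limit $H+\theta Q$. Note that $s_{H+\theta Q}-\theta\one=s_H$. Given $\delta$, take $M$ so large that $|\theta Q|<\delta/3$ on $T$ and that the increments of $g_n$ are eventually bounded by $Kn$. By (a), the same bound holds for every hive with the boundary values of $g_n$. Proposition \ref{glue}, applied with $\delta/3$, now gives
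\[
\liminf_{n\to\infty}n^{-2}\log W_n(H,\delta)\ge\int_T\sigma(s_H).
\]
This is the required lower bound.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{SIG}}

Let $H_m\to H$ uniformly, with bounded Lipschitz constants. Then $W_n(H_m,\delta/2)\le W_n(H,\delta)$ for large $m$. So Theorem \ref{HIVE} gives
\begin{equation}\label{usc}
\limsup_{m\to\infty}\int_T\sigma(s_{H_m})\le\int_T\sigma(s_H).
\end{equation}
The symmetry of $\sigma$ follows from Theorem \ref{HIVE} for $H=Q_s$ and the symmetries of $T$.

Separate concavity follows from \eqref{usc} by the usual lamination argument of the calculus of variations. Let $s=ps'+(1-p)s''$, where $s'$ and $s''$ differ only in the $k$th coordinate. Choose a periodic $C^1$ function $\psi$ such that $-\psi''$ equals $s_k'-s_k$ on a fraction $p$ of the period and $s_k''-s_k$ on the rest. Then $H_m=Q_s+m^{-2}\psi(mx_k)$ is a continuum hive, and \eqref{usc} gives
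\[
p\,\sigma(s')+(1-p)\,\sigma(s'')\le\sigma(s).
\]

A nonnegative concave function on $[0,\infty)$ is nondecreasing. Multiplying its argument by $1-t$ multiplies its value by at least $1-t$. Hence, for $0\le t\le1$,
\begin{equation}\label{scale}
\sigma(s')\ge(1-t)^3\sigma(s)\qquad\text{whenever }s'\ge(1-t)s .
\end{equation}
This shows that $\sigma$ is lower semicontinuous, and therefore continuous.

By \eqref{crude} and symmetry, $\sigma(s)=0$ if some $s_k$ is zero. In the notation of Lemma \ref{open}, we can fit into $LP$ a number of order $L^2$ of the functions $B_\varrho$ with well separated supports. Adding any subset of them to $G$ gives an integral hive. Thus $\sigma(\one/M)>0$ for every $M$, and $\sigma>0$ on $(0,\infty)^3$ by monotonicity. The failure of concavity is shown in Section \ref{S3}.\hfill\qedsymbol

\section{Application to multiplicities in tensor products}\label{S2}

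\subsection{Relation between hives and multiplicities}

Let $\alpha,\beta,\kappa$ be dominant weights of $U(n)$. By the theorem of Knutson and Tao \cite{KT,Bu}, $a(\alpha,\beta;\kappa)$ is the number of integral hives on $nT$, up to additive constants, whose counterclockwise increments along the three sides are $\alpha$, $\beta$ and $\kappa^*$. Also
\begin{equation}\label{chain}
a(\lambda^1,\dots,\lambda^N;\nu)=\sum\ \prod_{j=1}^{N-1}a(\tau^j,\lambda^{j+1};\tau^{j+1}),
\end{equation}
where $\tau^1=\lambda^1$, $\tau^N=\nu$, and the sum is over the intermediate weights. An interior side of $n\Pi$ is read in opposite directions by its two triangles, and reversing the direction replaces a weight by its dual. So \eqref{chain} is the number of normalized integral hives on $n\Pi$ with boundary increments $\lambda^1,\dots,\lambda^N,\nu^*$.

\subsection{Proof of Theorem \ref{LD} and Corollary \ref{LDP}}

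Theorem \ref{HIVE} controls the boundary of a hive only approximately. The next lemma allows two of the three sides to be prescribed.

\begin{lem}\label{pieri}
Suppose that $\alpha_n,\alpha_n'$ have a common profile, that $\beta_n,\beta_n'$ have a common profile, and that $\kappa_n$ has profile $\kappa$, with $a(\alpha_n,\beta_n;\kappa_n)>0$. Then there are weights $\kappa_n'$ with profile $\kappa$ such that
\[
a(\alpha_n',\beta_n';\kappa_n')\ge e^{-o(n^2)}\,a(\alpha_n,\beta_n;\kappa_n).
\]
\end{lem}

\begin{proof}
We omit the index $n$. Let $\omega=\max(\alpha,\alpha')$, taken entrywise. The dominant weights $\min(\alpha'+t,\omega)$, $t=0,1,\dots$, lead from $\alpha'$ to $\omega$. The dominant weights $\max(\omega-t,\alpha)$ lead from $\omega$ to $\alpha$. There are $O(n)$ steps, and each adds or removes a vector of zeros and ones. By Pieri's rule, $V_\alpha$ is contained in the tensor product of $V_{\alpha'}$ with $O(n)$ exterior powers of $\C^n$ and its dual, of total degree $\|\alpha-\alpha'\|_1$. Doing the same for $\beta$, we get
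\[
V_\alpha\otimes V_\beta\subset V_{\alpha'}\otimes V_{\beta'}\otimes U.
\]
Here the weights of $U$ have $\ell^1$ norm at most $d=\|\alpha-\alpha'\|_1+\|\beta-\beta'\|_1=o(n^2)$, and $\dim U\le\binom{O(n^2)}{d}=e^{o(n^2)}$. The multiplicity of $V_\kappa$ in $V_{\kappa'}\otimes U$ is at most the multiplicity of the weight $\kappa-\kappa'$ in $U$. Hence
\[
a(\alpha,\beta;\kappa)\le\dim U\cdot\max_{\|\kappa'-\kappa\|_1\le d}a(\alpha',\beta';\kappa').
\]
A maximizer $\kappa'$ has entries $O(n)$, because it occurs in $V_{\alpha'}\otimes V_{\beta'}$. So the maximizers have the required profile.
\end{proof}

\noindent\emph{Completion of the proof of Theorem \ref{LD}.}
By (a), the set $\hcal(\bl;\nu)$ is uniformly Lipschitz, hence compact. So the supremum is attained, by \eqref{usc}.

Consider the rescaled hives counted by the sum in the theorem. They are also uniformly Lipschitz. As $n\to\infty$ and $\delta\to0$, all their limit points lie in $\hcal(\bl;\nu)$. If this set is empty, the sum vanishes for small $\delta$ and large $n$. Otherwise fix $\eps>0$. By Theorem \ref{HIVE}, applied on each $T_j$, every $H\in\hcal(\bl;\nu)$ has a neighborhood that contains at most $\exp(n^2(\Phi+\eps))$ of these hives for large $n$. Finitely many such neighborhoods cover $\hcal(\bl;\nu)$. This proves the upper bound.

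For the lower bound, take $H\in\hcal(\bl;\nu)$. Let $\tau^j,\lambda^{j+1},(\tau^{j+1})^*$ be its profiles on the sides of $T_j$. Apply Theorem \ref{HIVE} on $T_j$, with $\delta$ tending slowly to zero, and select the most frequent of the $e^{O(n\log n)}$ possible boundary values. For concave functions with bounded slopes, uniform convergence implies $L^1$ convergence of the derivatives. We therefore get weights $\alpha^j_n,\beta^j_n,\kappa^j_n$ with profiles $\tau^j,\lambda^{j+1},\tau^{j+1}$ such that
\[
a(\alpha^j_n,\beta^j_n;\kappa^j_n)\ge\exp\Big(n^2\int_{T_j}\sigma(s_H)-o(n^2)\Big).
\]
Starting from $\tau^1_n=\lambda^1_n$, Lemma \ref{pieri} successively provides weights $\tau^{j+1}_n$ with profile $\tau^{j+1}$ such that $a(\tau^j_n,\lambda^{j+1}_n;\tau^{j+1}_n)$ satisfies the same bound. The weights $\tau^N_n$ have profile $\nu$. By \eqref{chain},
\[
a(\bl_n;\tau^N_n)\ge\exp\Big(n^2\int_\Pi\sigma(s_H)-o(n^2)\Big),
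\]
which proves the lower bound.\hfill\qedsymbol

\medskip
\noindent\emph{Proof of Corollary \ref{LDP}.}
All the measures are supported on a fixed set of uniformly bounded profiles, which is compact in $L^1$. On a compact space, matching upper and lower estimates for small balls imply the large deviation principle \cite[Theorem 4.1.11]{DZ}. By Theorem \ref{LD} and a finite covering, $n^{-2}\log\sum_\kappa a(\bl_n;\kappa)$ tends to $\max_\kappa\Phi(\bl;\kappa)$. This proves the assertion for $M_n$.

For $M_n'$, use Weyl's formula
\[
\log\dim V_\kappa=\sum_{i<j}\log\Big(1+\frac{\kappa_i-\kappa_j}{j-i}\Big).
\]
Dominated convergence, with a majorant of the form $\log(1+C/(u-t))$, shows that $n^{-2}\log\dim V_{\kappa_n}\to\dcal(\kappa)$ along every sequence $\kappa_n$ with profile $\kappa$. The estimates for small balls now follow from Theorem \ref{LD}.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{PW}}

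To apply Proposition \ref{glue}, we need a real hive that is close to a given continuum hive and has exactly the given boundary. We first adjust two sides.

\begin{lem}\label{two}
Let $g$ be a real hive on $nT$. On two sides, prescribe nonincreasing sequences that differ from the increments of $g$ by at most $d$ in each entry. Then there is a hive with the prescribed increments on these sides, all of whose increments differ from those of $g$ by at most $6d$.
\end{lem}

\begin{proof}
It suffices to change one side, from $\lambda$ to $\lambda'$, while keeping a second side $\mu$ fixed and changing all increments by at most $3d$. The data $(g,\lambda',d)$ range over a rational polyhedral cone. By rational approximation, compactness and scaling, we may take them to be integral.

Adding an affine function replaces $\lambda$ by $\lambda+d$, keeps $\mu$, and changes the increments by at most $d$. The weights $\max(\lambda+d-t,\lambda')$, $0\le t\le2d$, then lead to $\lambda'$. So it is enough to show that subtracting a vector of zeros and ones from $\lambda$ can be done while changing each increment by at most $1$. After adding another affine function, we may assume that $\lambda,\lambda',\mu$ are partitions. Then $\lambda/\lambda'$ is a vertical strip.

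We use the standard bijection between integral hives and Littlewood--Richardson tableaux \cite{Bu}. After a symmetry of the triangle, index its lattice points by $0\le j\le i\le n$, so that the sides $j=0$ and $i=n$ carry $\lambda$ and $\mu$. Let $S$ be the corresponding tableau, with inner shape $\lambda$ and content $\mu$. Let $\lambda^{(j)}$ be the union of $\lambda$ and the boxes of $S$ with entries at most $j$. Up to a constant, $g(i,j)$ is the number of boxes in the first $i$ rows of $\lambda^{(j)}$.

Perform jeu de taquin slides into the boxes of $\lambda/\lambda'$, from the bottom to the top. The result is a Littlewood--Richardson tableau with inner shape $\lambda'$ and content $\mu$ \cite{F}. Let $g'$ be its hive. Slides commute with restriction to the entries at most $j$. So $f(i,j)=g(i,j)-g'(i,j)$ is the number of holes that lie in the first $i$ rows just after they have passed those entries.

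For fixed $j$, these holes lie in distinct rows. Indeed, number the boxes of $\lambda/\lambda'$ from the top down. The numbered holes form a standard tableau that is jeu de taquin equivalent to this one \cite{BSS}, so each number lies in a lower row than its predecessor. Also, a hole descends at most one row while passing the entries equal to $j$, since these form a horizontal strip. Therefore
\[
f(i,j)-f(i-1,j)\in\{0,1\},\qquad f(i,j-1)-f(i,j)\in\{0,1\}.
\]
The increments of $f$ in the third direction are differences of two such numbers. Hence all increments of $f$ have absolute value at most $1$.
\end{proof}

\begin{lem}\label{three}
Let $g$ be a real hive on $nT$. On all three sides, prescribe nonincreasing sequences with total sum zero that differ from the counterclockwise increments of $g$ by at most $d$ in each entry. Then there is a function $u$ on $nT$ with these boundary increments, such that
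\[
Ru\ge-48d/n\qquad\text{and}\qquad|u-g|=O(dn).
\]
\end{lem}

\begin{proof}
Let $b$ be the function on the boundary that has the prescribed increments and agrees with $g$ at one vertex. By Lemma \ref{two}, for $k=1,2,3$ there is a hive $g_k$ that equals $b$ on the two sides other than the $k$th, and whose increments are within $6d$ of those of $g$. In particular $|g_k-g|=O(dn)$.

Let $\chi_k$ be the barycentric coordinate on $nT$ that vanishes on the $k$th side. Put
\[
u=\chi_1g_1+\chi_2g_2+\chi_3g_3=g_1+\chi_2(g_2-g_1)+\chi_3(g_3-g_1).
\]
Then $u=b$ on all three sides. Each $\chi_k$ is affine, with increments bounded by $1/n$, and the increments of $g_k-g_1$ are bounded by $12d$. By \eqref{prod}, $Ru$ differs from a convex combination of the $Rg_k$ by at most $4\cdot12d/n$.
\end{proof}

\noindent\emph{Completion of the proof of Theorem \ref{PW}.}
The upper bound follows from Theorem \ref{LD}.

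Let $q$ be the continuum hive on $\Pi$ that vanishes at the vertices of the $T_j$ and differs from $Q$ by an affine function on each $T_j$. It has $s_q=\one$, and its profile on every side is $2\rho$. By hypothesis, for some $\theta_0>0$ there is a continuum hive $H^\circ$ whose boundary profiles are those of $\hcal(\bl;\nu)$ minus $2\theta_0\rho$.

Take $H\in\hcal(\bl;\nu)$. Let $\theta=1/M<\min(\theta_0,1/2)$ and $t=\theta/\theta_0$, and put
\[
H_t=(1-t)H+tH^\circ .
\]
Its boundary profiles are $\lambda^j-2\theta\rho$ and $\nu^*-2\theta\rho$.

The sequences $\lambda^j_n-2\theta\rho_n$ and $\nu_n^*-2\theta\rho_n$ are nonincreasing, because the weights lie in the open chamber and $2\theta<1$. They have total sum zero. In each entry they are within $o(n)$ of the boundary increments of the hive $n^2H_t(x/n)$. Prescribe them on the boundary of $n\Pi$. On each interior side, prescribe the increments of $n^2H_t(x/n)$ plus a constant. The constants can be chosen successively so that the sum around each triangle vanishes, and they are $o(n)$.

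Apply Lemma \ref{three} on each triangle, and match the additive constants along the row. We get functions $u_n$ on $n\Pi$ with the prescribed boundary increments, such that $Ru_n\ge-o(1)$ in each triangle and $n^{-2}u_n(nx)\to H_t(x)$ uniformly. We may take $u_n$ to vanish at the fixed vertex. Put
\[
g_n(x)=u_n(x)+\theta n^2q(x/n).
\]
For large $n$ this is a hive with $Rg_n\ge\theta/2$ in each triangle. Its boundary increments are exactly $\lambda^1_n,\dots,\lambda^N_n,\nu_n^*$, and its rescaled limit is $H_t+\theta q$. Since $s_{H_t}\ge(1-t)s_H$, Proposition \ref{glue} and \eqref{scale} give
\[
\liminf_{n\to\infty}\frac1{n^2}\log a(\bl_n;\nu_n)\ge\int_\Pi\sigma(s_{H_t})\ge(1-t)^3\int_\Pi\sigma(s_H).
\]
Let $M\to\infty$, so that $t\to0$, and take the supremum over $H$.\hfill\qedsymbol

\section{Example: multiples of $\rho$}\label{S3}

The continuum hive $Q_s$, corrected by an affine function so as to vanish at the vertices of $T$, has boundary profiles
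\[
(s_2+s_3)\rho,\qquad(s_3+s_1)\rho,\qquad(s_1+s_2)\rho .
\]
So any three multiples of $\rho$ whose coefficients satisfy the triangle inequalities bound a continuum hive. By triangulating a plane polygon with $N$ sides of length $p$ and one side of length $r$, we see that $\hcal(p\rho,\dots,p\rho;r\rho)$ is nonempty for $0\le r\le Np$. It follows that these profiles are interior when $0<r<Np$.

Let $p,r$ be positive integers with $r<Np$. Let $n$ be odd, so that $\rho_n$ is integral. By Theorem \ref{PW}, the multiplicity of $V_{r\rho_n}$ in the tensor power $V_{p\rho_n}^{\otimes N}$ is
\[
\exp\big(n^2\,\Phi(p\rho,\dots,p\rho;r\rho)+o(n^2)\big).
\]

We next take $N=2$ and let the common coefficient tend to zero.

\begin{prop}
Put $\phi(p)=\Phi(p\rho,p\rho;p\rho)$. Then $\phi(0)=0$, and for real $p>0$,
\[
0<\tfrac12\,\sigma\big(\tfrac p2\one\big)\le\phi(p)\le16p^2\log\Big(e+\frac e{4p}\Big).
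\]
Consequently neither $\sigma$ nor $\Phi$ is concave.
\end{prop}

\begin{proof}
For $p=0$ the only hive is $H=0$. The lower bound comes from the quadratic hive with $s=\frac p2\one$, since $T$ has area $\frac12$.

For the upper bound, take $\lambda_n=\lfloor p\rho_n\rfloor$ and $k=\lceil pn\rceil$, and twist $V_{\lambda_n}$ by $\det^k$. The twisted weight and all highest weights in its tensor square are partitions with at most $n$ rows and at most $m=4k$ columns. There are $e^{O(n)}$ such partitions. Littlewood--Richardson coefficients are invariant under transposition of all three diagrams. So each multiplicity is at most the dimension of an irreducible representation of $U(m)$ whose highest weight has entries in $[0,n]$. By Weyl's formula, the logarithm of this dimension is at most
\[
m\sum_{d=1}^m\log\Big(1+\frac nd\Big)=m\log\binom{n+m}{m}\le m^2\log\Big(e+\frac{en}m\Big).
\]
Theorem \ref{LD} gives the upper bound.

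Both $\phi(p)$ and $\sigma(\frac p2\one)$ vanish at $p=0$, are positive for $p>0$, and are $o(p)$ as $p\to0$. So neither is concave.
\end{proof}

This completes the proof of Theorem \ref{SIG}. It also shows that the log-concavity of multiplicities proposed by Okounkov \cite{O}, which was disproved by Chindris, Derksen and Weyman \cite{CDW}, fails already at the leading order in large rank.

\section{Final comments}\label{S4}

\subsection{The surface tension}
We have not found a closed form for $\sigma$. Integral hives correspond to tilings by squares and triangles \cite{Pu}. The entropy of such tilings was computed for certain slopes, by a nonrigorous Bethe ansatz, by Widom \cite{W} and Kalugin \cite{Ka}. By the theorems above, a formula for this one function of three variables would make the variational problem \eqref{Phi} explicit for all $N$ and all profiles. Since $\sigma$ is not concave, the usual argument for uniqueness of the maximizer is unavailable, and we do not know when uniqueness holds.

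\subsection{Walls and other groups}
Theorem \ref{LD} allows weights on the walls of the Weyl chamber, but Theorem \ref{PW} does not. The open chamber was used only to construct the real hives $g_n$. By Proposition \ref{glue}, a pointwise result on the walls would follow from a corresponding construction of real hives. Our argument does not cover the orthogonal and symplectic groups, for which a substitute for Theorem \ref{KAR} would be needed.

\end{document}
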